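\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\title[Space-time periodic Schr\"odinger equations]{Absolute continuity of the quasi-energy spectrum for space-time periodic Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

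\begin{abstract}
We prove that the monodromy operator of a Schr\"odinger equation with a real-analytic potential, periodic in space and in time, has no eigenvalues in dimension $d\le3$. Its spectrum is purely absolutely continuous if $d\le2$, or if $d=3$ and the period lattice is rational, for instance cubic. The size of the potential and the driving frequency are arbitrary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and existing results}
Let $\Gamma$ be a lattice in $\R^d$ and let $T>0$. We study the equation
\begin{equation}\label{eq}
(-i\partial_t-\Delta+V(t,x))u=0\quad\text{in }\R\times\R^d,
\end{equation}
where the real-valued potential is periodic in all the variables:
\begin{equation}\label{per}
V(t+T,x)=V(t,x+\gamma)=V(t,x),\qquad \gamma\in\Gamma .
\end{equation}
It describes an electron in an irradiated crystal, or an atom in a modulated optical lattice. Its long time behaviour is governed by the monodromy operator
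\[
\cM:u(0,\cdot)\longmapsto u(T,\cdot),
\]
which is unitary in $L^2(\R^d)$. An eigenvector of $\cM$ is a localized state that returns to itself, up to a phase, after each period. We ask whether such states exist and, more generally, whether the spectrum of $\cM$ is purely absolutely continuous.

For time-independent $V$, absolute continuity is a theorem of Thomas \cite{Th}. The Bloch fibers then have compact resolvent. This excludes singular continuous spectrum, and it allows a flat band to be continued to complex quasi-momenta. The same structure underlies the later theory; see the survey \cite{Ku16} and the recent paper \cite{Li}. The fibers of \eqref{eq} are not elliptic, and their eigenvalues are typically dense even for $V=0$. As Kuchment points out in \cite[\S4]{Ku23}, the analytic theory of dispersion relations breaks down for such equations. The obstruction is not only technical: in the nearest neighbour tight-binding model, a sinusoidal field of suitable amplitude turns every state into a bound state \cite{DK}.

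Most spectral results on time-periodic equations concern other geometries. Potentials decaying in space were treated by Yajima \cite{Ya} and Howland \cite{Ho79}. On the circle, Howland \cite{Ho89} excluded absolutely continuous spectrum. On tori, Bourgain \cite{Bo} bounded the growth of Sobolev norms, and Eliasson and Kuksin \cite{EK} proved reducibility for small potentials and most frequencies. For driven crystals, Sagiv and Weinstein \cite{SW} established effective quasi-energy gaps under weak and slow forcing. To our knowledge, neither absolute continuity nor absence of eigenvalues has been proved for general analytic potentials obeying \eqref{per}, in any dimension.

\subsection{Main results and outline}
Let $\Gamma^*=\{m\in\R^d;\ m\cdot\Gamma\subset2\pi\Z\}$. We call $\Gamma$ \emph{rational} if the products $m\cdot m'$, $m,m'\in\Gamma^*$, lie in a discrete subgroup of $\R$. The simple, body-centred and face-centred cubic lattices are rational.

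\begin{theorem}\label{thm1}
Let $d\le3$, and let $V$ be a real-valued, real-analytic function satisfying \eqref{per}.
\begin{enumerate}
\item[(i)] The operator $\cM$ has no eigenvalues.
\item[(ii)] If $d\le2$, or if $\Gamma$ is rational, the spectrum of $\cM$ is purely absolutely continuous.
\end{enumerate}
\end{theorem}

The proof uses a result on the fibers which holds in every dimension. Put $\LL=\frac{2\pi}{T}\Z\times\Gamma^*$. For a site $\alpha=(\nu,m)\in\LL$ and $k\in\C^d$, set
\[
|\alpha|=\max(|\nu|,|m|),\qquad p_\alpha(k)=\nu+(m+k)\cdot(m+k).
\]
In the Fourier basis, $-i\partial_t+(-i\nabla+k)^2+V$ with periodic boundary conditions becomes the operator
\[
(K(k)\psi)_\alpha=p_\alpha(k)\psi_\alpha+\sum_{\beta\in\LL}\widehat V(\alpha-\beta)\psi_\beta
\]
in $\ell^2(\LL)$. It is selfadjoint for real $k$.

\begin{theorem}\label{thm2}
Let $d\ge1$ and let $V$ be as in Theorem \ref{thm1}. There is $q>0$ such that, for a.e.\ $k\in\R^d$, the operator $K(k)$ has pure point spectrum, its eigenvalues have finite multiplicity, and each eigenvector satisfies
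\begin{equation}\label{decay}
|\psi_\alpha|\le C_\psi\exp\big(-|\alpha|/\log^q(2+|\alpha|)\big).
\end{equation}
\end{theorem}

Our starting point is the method by which Choulli, Kian and Soccorsi \cite{CKS} recovered a time-dependent potential in a periodic waveguide. After a Floquet-Bloch-Gel'fand (FBG) decomposition, they follow H\"ahner \cite{Ha} and invert the space-time operator at a complex frequency on a shifted lattice. There the imaginary part of the symbol stays away from zero, uniformly in the time frequency. For us this uniformity provides a complex quasi-momentum at which all truncations of $K(k)$ are invertible. We carry this information down to real quasi-momenta by potential theory, in place of analytic Fredholm theory. For $d\le3$ the loss in this step is smaller than the gain \eqref{decay}.

Section \ref{sec2} introduces the quasi-energy operator and its finite reductions. Theorem \ref{thm2} is proved in section \ref{sec3}. Section \ref{sec4} deals with complex quasi-momenta and gives Theorem \ref{thm1}(i). Part (ii) is proved in section \ref{sec5}.

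\begin{remark}
Theorem \ref{thm1} covers a crystal in a uniform alternating field. Replace $-\Delta$ by $(-i\nabla-\mathbf A(t))^2$, with $\mathbf A$ real-analytic, $T$-periodic and of mean zero. The Kramers-Henneberger substitution $u(t,x)=e^{-i\int_0^t|\mathbf A|^2}w(t,x+2\int_0^t\mathbf A)$ leads back to \eqref{eq}, with the potential $V(t,x-2\int_0^t\mathbf A)$. On the other hand, we do not settle the case $d\ge4$, nor the existence of singular continuous spectrum for irrational lattices in dimension three.
\end{remark}

\section{Quasi-energy operator}\label{sec2}

\subsection{FBG decomposition}
Let $\cK$ be the selfadjoint operator $-i\partial_t-\Delta+V$ in $L^2((\R/T\Z)\times\R^d)$. By \cite{Ho79,Ya}, $e^{-iT\cK}$ is unitarily equivalent to $\mathrm{Id}\otimes\cM$. It is therefore enough to prove Theorem \ref{thm1} for $\cK$. Taking Fourier transforms and writing the spatial frequency as $m+k$, we get
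\begin{equation}\label{fbg}
\cK\simeq\int^\oplus_{\R^d/\Gamma^*}K(k)\,dk .
\end{equation}

We fix a closed ball $\cB\subset\R^d$ containing a fundamental cell of $\Gamma^*$, and an arbitrary compact interval $I$ of energies. Constants $C,c>0$ may depend on $V,\Gamma,T,\cB,I$. Throughout, $N$ is a large power of $2$ and
\[
L=\log^2N .
\]
Thus $e^{-cL}$ is smaller than any negative power of $N$. For $X,X'\subset\LL$ we write $V_{XX'}$ for the corresponding block of the convolution by $\widehat V$, $K_X(k)$ for the compression of $K(k)$ to $\ell^2(X)$, and $G_X=(K_X(k)-E)^{-1}$. Vectors are extended by zero. For $\rho>0$ we put $Q_\rho=\{|\alpha|\le\rho\}$ and $K_\rho=K_{Q_\rho}$.

Let $\|A\|_\sigma$ be the supremum of the row and column sums of $|A_{\alpha\beta}|e^{\sigma|\alpha-\beta|}$. This norm is submultiplicative and dominates the operator norm. By analyticity we may fix $\sigma>0$ with $\|V\|_\sigma<\infty$.

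\subsection{Reduced operators}
We first eliminate the sites which are far from the energy shell.

\begin{lemma}\label{schur}
Let $X=S\cup O$ be a partition of a finite set, and let $\Lambda\ge L$. Assume that $(k,E)\in\C^d\times\C$ satisfies $|p_\alpha(k)-E|\ge\Lambda/2$ on $O$. Then $\|G_O\|_\sigma\le4/\Lambda$. The matrices
\begin{gather*}
\Sigma=V_{SO}G_OV_{OS},\qquad F=K_S(k)-E-\Sigma,\\
R=1_S-G_OV_{OS},\qquad R'=1_S-V_{SO}G_O
\end{gather*}
satisfy $(K_X(k)-E)R=F$, and every null vector $u$ of $K_X(k)-E$ equals $R1_Su$. Moreover $F$ is invertible if and only if $K_X(k)-E$ is, and then
\begin{equation}\label{sch}
G_X=G_O+RF^{-1}R',\qquad \|F^{-1}\|\le\|G_X\|\le1+2\|F^{-1}\|.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $G_O$ comes from the Neumann series, since $\Lambda\ge4\|V\|_\sigma$. The rest is the Schur complement formula, together with $\|R\|,\|R'\|\le1+C/\Lambda$.
\end{proof}

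Call two sites neighbours if $|\alpha-\beta|\le L$, and call the connected components of $S$ its \emph{clusters}. The part $F_0$ of $F$ which is block diagonal with respect to the clusters satisfies
\begin{equation}\label{block}
\|F-F_0\|_{\sigma/2}\le Ce^{-\sigma L/2}.
\end{equation}
The next statement is the separation lemma used by Bourgain \cite{Bo} and extended to all lattices in \cite{BM}. We include the proof.

\begin{lemma}\label{cluster}
There is $C_1\ge1$, depending only on $d$, with the following property. If $\Lambda\ge L$, $E\in\R$, $k\in\R^d$ and $\dist(k,\cB)\le1$, every cluster of a subset of $\{\alpha;\ |p_\alpha(k)-E|\le\Lambda\}$ has diameter at most $\Lambda^{C_1}$.
\end{lemma}

\begin{proof}
The momenta of two neighbours in this set satisfy
\[
|m-m'|+\big||m|^2-|m'|^2\big|\le\Lambda':=C\Lambda .
\]
It suffices to bound, by a power of $\Lambda$, the number of steps in a chain of distinct points of $\Gamma^*$ linked by this relation. Let $\ell_r$ be the largest number of steps when the steps span a space of dimension at most $r$. Then $\ell_0=0$.

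Consider a chain whose steps span a space $\mathcal V$ of dimension $r$, and which has at least $n=\ell_{r-1}+1$ steps. Each of its points $m$ lies in a subchain of $n$ steps, and these steps span $\mathcal V$. Hence there are independent $j_1,\dots,j_r\in\Gamma^*\cap\mathcal V$, of the form $m'-m$, with $|j_i|\le n\Lambda'$ and $|m\cdot j_i|\le(n\Lambda')^2$. Since $|j_1\wedge\dots\wedge j_r|\ge c$, Cramer's rule bounds the projection of $m$ on $\mathcal V$ by $C(n\Lambda')^{r+1}$. All points of the chain have the same component orthogonal to $\mathcal V$. Thus $\ell_r\le C(n\Lambda')^{d(d+1)}$, and we conclude by induction on $r$.
\end{proof}

\section{Spectral analysis of the fibers}\label{sec3}
We follow the scheme of von Dreifus and Klein \cite{vDK} for Anderson localization, with the quasi-momentum in the role of the random parameter. Put
\[
X_N=Q_{8N}\setminus Q_N,\qquad a=2d+4 .
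\]

\subsection{Resolvent estimates}
The first lemma is an estimate of Wegner type. It holds because states of high energy have a large velocity.

\begin{lemma}\label{wegner}
Let $\lambda:\cB\to I$ have Lipschitz constant at most $\sqrt N/4$. The set of $k\in\cB$ such that $\dist(\lambda(k),\spec K_{X_N}(k))\le2N^{-a}$ has measure at most $CN^{-d-2}$.
\end{lemma}

\begin{proof}
Cover $\cB$ by $CN^d$ balls of radius $1/N$, and consider one of them, with centre $k_0\in\cB$. Put
\[
S=\{\alpha\in X_N;\ |p_\alpha(k_0)-\lambda(k_0)|\le L\}.
\]
For complex $(k,E)$ with $|k-k_0|\le N^{-1/2}$ and $|E-\lambda(k_0)|\le1$, the number $p_\alpha(k)-E$ varies by at most $C(1+|m|N^{-1/2})$. Its modulus exceeds $|m|^2/2$ if $|m|>10\sqrt N$. So Lemma \ref{schur} applies on this set with $\Lambda=L$, and $\|\Sigma\|\le C/L$. By Cauchy's estimates, $k\mapsto\Sigma(k,\lambda(k))$ has Lipschitz constant at most $C\sqrt N/L$ on our ball.

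On $S$ we have $|m|\ge\frac34\sqrt N$. Given a cluster, let $\theta=m/|m|$ for one of its sites. By Lemma \ref{cluster}, $\theta\cdot\nabla p_\alpha\ge\sqrt N$ on the whole cluster. Take $E=\lambda(k)$. Each ordered eigenvalue of the corresponding Hermitian block of $F_0$ then increases in the direction $\theta$ at a rate at least $\sqrt N/2$. It lies in $[-\eta,\eta]$ on a subset of the ball of measure at most $C\eta N^{1-d}$.

By \eqref{sch} and \eqref{block}, the condition in the statement forces $F_0$ to have an eigenvalue in $[-CN^{-a},CN^{-a}]$. Summing over at most $CN^{d+1}$ eigenvalues and over the balls gives the bound $CN^{d+2-a}$.
\end{proof}

\begin{lemma}\label{green}
Let $k\in\cB$, $E\in\R$, and let $X$ be a finite set with $\|G_X\|\le2N^a$. If a polynomially bounded sequence $\psi$ satisfies $(K(k)-E)\psi=0$ on $X$, then
\[
|\psi_\alpha|\le CN^a\sum_{\beta\notin X}e^{-|\alpha-\beta|/L^{C_1}}|\psi_\beta|,\qquad\alpha\in X .
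\]
\end{lemma}

\begin{proof}
Take $S=\{\beta\in X;\ |p_\beta(k)-E|\le L\}$ and $\varphi(\beta)=-|\beta-\alpha|/L^{C_1}$. By \eqref{sch} and \eqref{block}, $\|F_0^{-1}\|\le CN^a$. Since $\varphi$ varies by at most $1$ on each cluster, the same bound holds for $e^\varphi F_0^{-1}e^{-\varphi}$. By \eqref{block} it holds for $e^\varphi F^{-1}e^{-\varphi}$, and by \eqref{sch} for $e^\varphi G_Xe^{-\varphi}$. It remains to use $1_X\psi=-G_XV_{X,\LL\setminus X}\psi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
We prove a more precise statement. Set
\[
q=2C_1+1,\qquad h(N)=N/\log^{q+1}N .
\]

\begin{proposition}\label{loc}
For a.e.\ $k\in\cB$ the conclusions of Theorem \ref{thm2} hold. Moreover, let $E$ be an eigenvalue of $K(k)$, with eigenprojection $\Pi$ of rank $r$. For all large $N$, the matrix $K_N(k)$ has exactly $r$ eigenvalues in $[E-N^{-a},E+N^{-a}]$. They lie within $e^{-2h(N)}$ of $E$, and their spectral projection $\Pi_N$ satisfies $\|\Pi_N-\Pi\|\le e^{-2h(N)}$.
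\end{proposition}

\begin{proof}
Since $I$ is arbitrary, it is enough to consider energies in its interior. There are at most $CN^{(d+1)/3}$ ordered eigenvalues of $K_{N^{1/3}}(k)$, and they have Lipschitz constant $CN^{1/3}$. Replace each by the nearest point of $I$ and apply Lemma \ref{wegner}. By the Borel-Cantelli lemma, for a.e.\ $k$ and all large $N$,
\begin{equation}\label{double}
\dist\big(I\cap\spec K_{N^{1/3}}(k),\ \spec K_{X_N}(k)\big)>2N^{-a}.
\end{equation}

Fix such a $k$, and let $\psi\ne0$ be a polynomially bounded solution of $(K(k)-E)\psi=0$. Then $\dist(E,\spec K_{N^{1/3}}(k))\le N^{-a}$ for all large $N$. Otherwise Lemma \ref{green}, applied to $X=Q_{N^{1/3}}$ along a sequence of $N$, would give $\psi=0$. So \eqref{double} yields
\begin{equation}\label{nonres}
\dist(E,\spec K_{X_N}(k))\ge N^{-a},\qquad N\ge N_0(k,E).
\end{equation}
Lemma \ref{green}, with $X=X_N$ and $2N\le|\alpha|\le4N$, now gives \eqref{decay}. By Berezanskii's expansion theorem \cite{Be}, such a $\psi$ exists for almost every $E$ with respect to the spectral measure. Hence the spectrum is pure point. By \eqref{nonres}, the constant in \eqref{decay} is the same for all unit vectors of a given eigenspace. These vectors form a compact set, so $r<\infty$.

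Let now $\psi$ be a unit eigenvector of $K_N(k)$ with eigenvalue $E'$, where $|E'-E|\le N^{-a}$. By \eqref{nonres}, Lemma \ref{green} applies at the energy $E'$ to $X_M$, for every power of two $M\in[N_0,N/8]$. As $\psi$ vanishes outside $Q_N$, it satisfies \eqref{decay} with a constant independent of $N$. If there were $r+1$ orthonormal vectors of this kind for infinitely many $N$, a subsequence would converge to $r+1$ orthonormal vectors in the range of $\Pi$. So there are at most $r$.

Conversely, \eqref{decay} gives $\|1_{\LL\setminus Q_N}\Pi\|+\|(K_N(k)-E)1_{Q_N}\Pi\|\le e^{-5h(N)}$. The spectral projection $\Pi_N$ of $K_N(k)$ for the interval of radius $e^{-2h(N)}$ about $E$ therefore satisfies $\|(1-\Pi_N)\Pi\|\le e^{-2h(N)}$. Its rank is thus exactly $r$, and the last claim follows.
\end{proof}

\section{Complex quasi-momenta}\label{sec4}
From now on $d\le3$. Given $k\in\R^d$ and a unit vector $e$, let $P$ be the diagonal operator with entries $P_\alpha=e\cdot(m+k)$. Then
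\begin{equation}\label{pencil}
K_N(k+ze)=K_N(k)+2zP+z^2 .
\end{equation}
We write $z=x+iy$. The function $\Im p_\alpha(k+ze)=2y(P_\alpha+x)$ does not depend on $\nu$.

\subsection{Shifted lattices and dissipative matrices}
We begin by choosing directions $e$ for which $P$ has a gap at zero.

\begin{lemma}\label{dir}
Let $H$ be large and $\kappa=H^{-2}$. There are $d$ linearly independent vectors $e=b/|b|$, with $b\in\Gamma$ and $|b|\le H$, having the following properties.
\begin{enumerate}
\item[(a)] The distance from $e$ to any proper subspace spanned by vectors of $\Gamma^*$ of length at most $H^{1/10}$ is at least $1/H$.
\item[(b)] The set $\cB_e=\{k\in\cB;\ |e\cdot(m+k)|\ge2\kappa\text{ for all }m\in\Gamma^*\}$ satisfies $|\cB\setminus\cB_e|\le C/H$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $CH^{3/5}$ subspaces in (a). Each is within distance $1$ of at most $CH^{d-1}$ of the vectors $b$, whose total number is at least $cH^d$. The remaining vectors are too numerous to lie in a hyperplane. Property (b) holds because $e\cdot\Gamma^*\subset(2\pi/|b|)\Z$.
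\end{proof}

By (a) and Cramer's rule, if $j_1,\dots,j_n\in\Gamma^*$, $0\le n<d$, are independent and of length at most $H^{1/10}$, then the orthogonal projection $\varpi$ onto their span with $e$ obeys
\begin{equation}\label{cramer}
|\varpi m|\le CH^2\max\big(|m\cdot e|,|m\cdot j_1|,\dots,|m\cdot j_n|\big).
\end{equation}

The next lemma rests on the contractivity of Liv\v sic's characteristic function. We write $\Im A=(A-A^*)/2i$.

\begin{lemma}\label{contr}
Let $A,B$ be square matrices with $B\ge0$ and $\Im A+B\ge\eta>0$. Then $\|(A+2iB)^{-1}\|\le1/\eta$, the number $\Phi=\log|\det(A+2iB)/\det A|$ lies in $[0,\infty]$, and
\[
\|A^{-1}\|\le(\eta^{-1}+2\|B\|\eta^{-2})\,e^{\Phi}.
\]
\end{lemma}

\begin{proof}
The first bound follows from $\Im(A+2iB)\ge B+\eta$. Put $G=(A+2iB)^{-1}$ and $\Theta=1-2iB^{1/2}GB^{1/2}$, so that $|\det\Theta|=e^{-\Phi}$. Given $f$, let $u=GB^{1/2}f$ and $g=B^{1/2}u$. Then $\|g\|^2\le\Im\langle(A+2iB)u,u\rangle=\Im\langle f,g\rangle$, whence
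\[
\|\Theta f\|^2=\|f\|^2+4\|g\|^2-4\Im\langle f,g\rangle\le\|f\|^2 .
\]
So $\Phi\ge0$ and $\|\Theta^{-1}\|\le e^\Phi$. Finally $A^{-1}=G+2iGB^{1/2}\Theta^{-1}B^{1/2}G$.
\end{proof}

\subsection{A logarithmic resolvent estimate}

\begin{proposition}\label{log}
There are sets $\cB^N\subset\cB$, with $|\cB\setminus\cB^N|\to0$, such that for large $N$ and all $E\in I$,
\[
\int_{\cB^N}\log^+\|(K_N(k)-E)^{-1}\|\,dk\le N\exp\big(-(\log N)^{1/100}\big).
\]
\end{proposition}

\begin{proof}
Take $H=(\log N)^{1/6}$, so that $L=H^{12}$, and put $Y=H^3$. Let $e$ be given by Lemma \ref{dir}, set $\cB^N=\cB_e$ and fix $k\in\cB_e$.

\emph{Step 1: reduction.} Let
\[
S=\{\alpha\in Q_N;\ |p_\alpha(k)-E|\le L(1+|P_\alpha|)\}.
\]
On $S$ we have $|m|\le2\sqrt N$. By \eqref{pencil}, Lemma \ref{schur} applies at $k+ze$ for $|z|\le4Y$, with $\Lambda=L$. It gives holomorphic matrices $\Sigma(z)$ and $F(z)$, which are Hermitian for real $z$. Since $\|\Sigma\|\le C/L$, Cauchy's estimate yields $\|\Sigma(z)-\Sigma(x)\|\le\kappa y$ on the rectangle
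\[
\mathcal R=\{|x|\le\kappa,\ 0\le y\le2Y\}.
\]
Put $J=\operatorname{sign}P$ and $A(z)=JF(z)$. The entries of $\Im\big(J(V_{SS}-\Sigma(x))\big)$ vanish if $J_\alpha=J_\beta$, and are bounded by $C_0e^{-\sigma|\alpha-\beta|}$ otherwise. Define a diagonal matrix $B$, independent of $z$, by
\[
B_{\alpha\alpha}=N^{-d-1}+C_0\sum_{\beta\in S,\ J_\beta\ne J_\alpha}e^{-\sigma|\alpha-\beta|}.
\]
Since $2yJ(P+x)\ge2\kappa y$, we obtain
\begin{equation}\label{diss}
\Im A(z)+B\ge\kappa y+N^{-d-1},\qquad z\in\mathcal R .
\end{equation}

\emph{Step 2: the trace of $B$.} Write $B=B_0+B_1$, where $B_1$ collects the terms of the sum with $|\alpha-\beta|\le H^{1/10}$. Note that $J_\alpha\neq J_\beta$ implies $|P_\alpha|,|P_\beta|\le|\alpha-\beta|$. For $t\ge1$, at most $CLt^2N^{(d-1)/2}$ sites of $S$ have $|P_\alpha|\le t$. As $d\le3$, this gives
\begin{equation}\label{B0}
\|B_0\|\le Ce^{-cH^{1/10}},\qquad\tr B_0\le CLNe^{-cH^{1/10}} .
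\end{equation}
Suppose that $\alpha=(\nu,m)$ and $\beta=(\nu',m+j)$ contribute to $B_1$. Then $0<|j|\le H^{1/10}$ and $|m\cdot e|\le L$. Since both sites are in $S$, also $|m\cdot j|\le L^2$. By \eqref{cramer}, $m$ is within $L^C$ of the origin if $d\le2$, and of a line depending on $j$ if $d=3$. Each $m$ carries at most $CL^2$ such sites. Hence
\begin{equation}\label{B1}
\tr B_1\le L^C\sqrt N .
\end{equation}

\emph{Step 3: descent to the real axis.} Set
\[
\Phi=\log\Big|\frac{\det(A+2iB)}{\det A}\Big|,\qquad
\Phi_1=\log\Big|\frac{\det(A+2iB_1)}{\det A}\Big| .
\]
At $z=iY$, \eqref{diss} gives $\Im A\ge H-\|B\|\ge1$. This is the shifted lattice estimate of \cite{Th,Ha,CKS}. It implies $\|A(iY)^{-1}\|\le1$, so $\Phi_1(iY)\le2\tr B_1$.

By \eqref{diss} and Lemma \ref{contr}, $\Phi$ is nonnegative on $\mathcal R$ and superharmonic near it. For $y\ge\kappa$ we have $\Im A+B_1\ge\kappa^2/2$ by \eqref{B0}. In that part of $\mathcal R$, the function $\Phi_1$ has the same two properties, and
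\[
\Phi\le\Phi_1+4\kappa^{-2}\tr B_0 .
\]
Let $z_1$ minimize $\Phi_1$ on the segment $\{|x|\le\kappa/2,\ y=\kappa\}$. In the rectangle above this segment, compare $\Phi_1$ with a multiple of the harmonic function $\cos(\pi x/\kappa)\sinh(\pi(2Y-y)/\kappa)$. The minimum principle gives $\Phi_1(z_1)\le2e^{\pi Y/\kappa}\Phi_1(iY)$. Since $Y/\kappa=(\log N)^{5/6}$, \eqref{B0} and \eqref{B1} lead to
\[
\Phi(z_1)\le N^{2/3}+L^CNe^{-c(\log N)^{1/60}} .
\]
In the square $(-\kappa,\kappa)\times(0,2\kappa)$, the harmonic measure seen from $z_1$ has density at least $c/\kappa$ on $[-\kappa/2,\kappa/2]$. So the mean of $\Phi$ over this interval is at most $C\Phi(z_1)$. By Lemma \ref{contr} and \eqref{sch},
\[
\frac1\kappa\int_{-\kappa/2}^{\kappa/2}\log^+\|(K_N(k+xe)-E)^{-1}\|\,dx\le C\log N+C\Phi(z_1).
\]
On each line parallel to $e$, the set $\cB_e$ is covered by $C/\kappa$ such segments. Fubini's theorem completes the proof.
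\end{proof}

\subsection{Proof of Theorem \ref{thm1}(i)}
Suppose that $E\in I$ is an eigenvalue of $\cK$. By \eqref{fbg} it is an eigenvalue of $K(k)$ on a set of positive measure. By Proposition \ref{loc}, there is a subset of positive measure on which $\|(K_N(k)-E)^{-1}\|\ge e^{h(N)}$ for all $N$ beyond a common threshold. The integral in Proposition \ref{log} is then at least $cN/\log^{q+1}N$, which is impossible for large $N$. \qed

\section{Absolute continuity}\label{sec5}
We assume the hypotheses of Theorem \ref{thm1}(ii), and suppose that $\cK$ has singular spectrum. This produces an eigenvalue $\lambda(k)$ whose gradient vanishes on a set of positive measure. The set may be totally disconnected, so $\lambda$ need not be locally constant. By continuing $\lambda$ into the complex domain, we show that it is nevertheless so close to a constant that Proposition \ref{log} is violated.

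\subsection{Auxiliary results}

\begin{lemma}\label{flat}
For a suitable $I$, there are a compact set $\cA\subset\cB$ of positive measure, integers $r,N_0\ge1$ and a function $\lambda:\cA\to I$, with $|\lambda(k)-\lambda(k')|=o(|k-k'|)$ uniformly, such that the following holds. For $k\in\cA$ and $N\ge N_0$, the matrix $K_N(k)$ has exactly $r$ eigenvalues within $N^{-a}$ of $\lambda(k)$. They lie within $e^{-h(N)}$ of $\lambda(k)$, and their spectral projection satisfies
\begin{equation}\label{slow}
2\|\Pi_NP\Pi_N\|\le e^{-h(N)}\quad\text{for every unit vector }e.
\end{equation}
\end{lemma}

\begin{proof}
There is a bounded Borel set $Z$ of measure zero with $1_Z(\cK)\ne0$. Take $I\supset Z$. By \eqref{fbg} and Theorem \ref{thm2}, $K(k)$ has an eigenvalue in $Z$ for $k$ in a set of positive measure. The pairs $(k,E)$ with $E\in Z$ and $1_{\{E\}}(K(k))\neq0$ form a Borel set with countable sections. By the Lusin-Novikov theorem we may select a Borel eigenvalue $\lambda(k)\in Z$. Let $\Pi(k)$ be its eigenprojection.

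By Lusin's theorem there is a compact set $\cA$ of positive measure on which $\lambda$ and $\Pi$ are continuous, the rank $r$ is constant, and the constants and thresholds of Proposition \ref{loc} are uniform. For $k,k'\in\cA$,
\[
(\lambda(k')-\lambda(k))\,\Pi(k)\Pi(k')=(k'-k)\cdot\Pi(k)(2m+k+k')\Pi(k').
\]
Taking traces gives, uniformly on $\cA$,
\[
\lambda(k')-\lambda(k)=v(k)\cdot(k'-k)+o(|k'-k|),\qquad v=\tfrac2r\tr\Pi(m+k)\Pi,
\]
and $v$ is continuous. A density point $k$ of $\cA$ can be approached from every direction, so $2\Pi(m+k)\Pi=v(k)\Pi$ there.

If $v(k)\ne0$ at a density point, then near $k$ the function $\lambda$ is bi-Lipschitz on the lines parallel to $v(k)$. One of these lines meets $\cA$ near $k$ in a set of positive length, which contradicts $|Z|=0$. So after shrinking $\cA$ we have $v=0$ and $\Pi P\Pi=0$. Now \eqref{slow} follows from $\|\Pi_N-\Pi\|\le e^{-2h(N)}$.
\end{proof}

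\begin{lemma}\label{pert}
Put $s=2a+6$. Given a small $\eta>0$, let $M$ be the largest power of two with $M^s\le1/\eta$. Let $k\in\cA$, $|e|=1$ and $|z|\le2\eta$. Then $K_M(k+ze)$ has exactly $r$ eigenvalues in the disc $|E-\lambda(k)|<\eta^{3/2}$, and
\begin{equation}\label{ann}
\|(K_M(k+ze)-E)^{-1}\|\le\eta^{-2}\quad\text{for }\eta^{3/2}\le|E-\lambda(k)|\le2\eta .
\end{equation}
Moreover, for $k,k'\in\cA$ close enough,
\begin{equation}\label{holder}
|\lambda(k)-\lambda(k')|\le2|k-k'|^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
The perturbation $2zP+z^2$ has norm at most $C\eta M$. By \eqref{slow}, its compression to the range of $\Pi_M$ has norm at most $C\eta^2$. Let $|E-\lambda(k)|\le2\eta$. The compression of $K_M(k+ze)-E$ to $\ker\Pi_M$ has an inverse bounded by $2M^a$. The Schur complement on the range of $\Pi_M$ is therefore
\[
\lambda(k)-E+O(\eta^2M^{a+2})=\lambda(k)-E+o(\eta^{3/2}).
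\]
This proves \eqref{ann}. The number of eigenvalues is found by continuity in $z$.

For \eqref{holder}, take $\eta=|k-k'|$ and $k'=k+\eta e$. The matrix $K_M(k')$ has an eigenvalue within $\eta^2$ of $\lambda(k')$, hence within $2\eta$ of $\lambda(k)$. By \eqref{ann} it is within $\eta^{3/2}$ of $\lambda(k)$.
\end{proof}

From now on we use the parameters
\[
H=L^{10},\qquad\kappa=L^{-20},\qquad\Lambda=L^{11},\qquad D=(2\Lambda)^{C_1},
\]
and $e$ is one of the directions given by Lemma \ref{dir}. The next two lemmas are needed only for $d=3$.

\begin{lemma}\label{kyfan}
Let $W_0,W_1$ be Hermitian matrices of size $n$, and let $\tau>0$. There are Borel functions $v_1,\dots,v_n$ such that, for $t$ outside a set of measure $Cn^2\|W_1\|/\tau$, the following holds. Every unit vector $u$ in a spectral subspace of $W_0+tW_1$ for an interval of length $\epsilon$ satisfies
\[
\min_i|\langle W_1u,u\rangle-v_i(t)|\le2\sqrt{\tau\epsilon}.
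\]
\end{lemma}

\begin{proof}
Let $f_i(t)$ be the sum of the $i$ lowest eigenvalues. By Ky Fan's principle it is the minimum of $\tr\Pi(W_0+tW_1)$ over orthogonal projections $\Pi$ of rank $i$. So $f_i$ is concave, and $-f_i''$ is a measure of mass at most $2n\|W_1\|$. By the Hardy-Littlewood maximal inequality, outside a set of the stated measure all $f_i$ are differentiable and
\[
f_i(t+\xi)\ge f_i(t)+\xi f_i'(t)-\tau\xi^2,\qquad\xi\in\R .
\]
Put $v_i=f_i'-f_{i-1}'$. Let $i$ be the index of the first eigenvalue in the given interval, and let $\Pi$ be the spectral projection for the lower ones. Ky Fan's principle for $\Pi$ gives $\tr\Pi W_1=f_{i-1}'(t)$. For $\Pi+\langle\cdot,u\rangle u$ it gives
\[
f_i(t+\xi)\le f_i(t)+\epsilon+\xi\big(f_{i-1}'(t)+\langle W_1u,u\rangle\big).
\]
Compare the two inequalities at $\xi=\pm\sqrt{\epsilon/\tau}$.
\end{proof}

Let $j\in\Gamma^*$ be primitive with $|j|\le L$. Let $\alpha=(\nu,m)\in Q_N$ satisfy $|m|\le2\sqrt N$, $|m\cdot e|\le2L$ and $|m\cdot j|\le\Lambda^2$. We call
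\[
X=Q_N\cap\{\alpha+(\mu,lj);\ l\in\Z,\ |(\mu,lj)|\le2D\}
\]
the \emph{patch} defined by $\alpha$ and $j$.

\begin{lemma}\label{patch}
Let $d=3$ and let $\Gamma$ be rational. There are a constant $C_2$ and a set $\cB_e'\subset\cB$, with $|\cB\setminus\cB_e'|\le1/L$, such that the following holds for $k\in\cB_e'$. If $X$ is a patch, $E\in\R$, and a unit vector $u$ satisfies $\|(K_X(k)-E)u\|\le L^{-10C_2}$, then $|\langle Pu,u\rangle|\ge L^{-C_2}$.
\end{lemma}

\begin{proof}
In the coordinates $(\mu,l)$ we have
\[
K_X(k)=p_\alpha(k)+W_0+(k\cdot j)W_1,\qquad P=e\cdot(m+k)+\tfrac12(e\cdot j)W_1,
\]
where $W_0=\mu+l^2|j|^2+2l\,m\cdot j+V_{XX}$ and $W_1=2l$. Apart from the scalar $p_\alpha(k)$, these matrices are determined by $j$, by the range of $\mu$, and by the numbers $m\cdot e$ and $m\cdot j$. The first number lies in $(2\pi/|b|)\Z$. The second lies in a fixed discrete group, and this is our only use of rationality. Hence there are at most $L^C$ possibilities, each of size at most $L^C$.

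Apply Lemma \ref{kyfan} to each of them with $\tau=L^{C_2}$. Remove the $k$ for which $k\cdot j$ is exceptional, and those for which
\[
\big|e\cdot(m+k)+\tfrac12(e\cdot j)\,v_i(k\cdot j)\big|\le2/\tau
\]
for some $i$. Since $\dist(e,\R j)\ge1/H$, moving $k$ orthogonally to $j$ shows that each condition of the second kind removes measure at most $CH/\tau$. The total is at most $L^C/\tau\le1/L$ if $C_2$ is large.

The vector $u$ is within $2\tau^{-5}$ of a unit vector in the spectral subspace of $K_X(k)$ for $[E-\tau^{-5},E+\tau^{-5}]$. Therefore $|\langle Pu,u\rangle|\ge2/\tau-L^C\tau^{-2}\ge1/\tau$.
\end{proof}

\subsection{Continuation of the eigenvalue}
For $d\le2$ put $\cB_e'=\cB$. Choose a compact set $\cA_e\subset\cA\cap\cB_e\cap\cB'_e$ with $|\cA\setminus\cA_e|\le C/L$. Let $\delta=L^{-C_3}$, where $C_3$ is large compared with the exponents $C$, $C_1$, $C_2$ and $s$. Define
\[
\eta(z)=\max(\Im z,N^{-s}),\qquad\cT=\{z\in\C;\ |z|\le2\eta(z),\ \Im z\le\delta\}.
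\]
The connected set $\cT$ is a truncated cone together with a small neighbourhood of its vertex.

\begin{proposition}\label{cont}
Let $k\in\cA_e$, $z\in\cT$ and $\eta=\eta(z)$. Then $K_N(k+ze)$ has exactly $r$ eigenvalues in the disc $|E-\lambda(k)|\le\eta^{4/3}$, and they all satisfy $|E-\lambda(k)|<\eta^{3/2}$.
\end{proposition}

\begin{proof}
Let $M$ be associated with $\eta$ as in Lemma \ref{pert}. If $y\le N^{-s}$ then $M=N$, and that lemma applies. By continuity in $z$, it remains to prove the last assertion for $y>N^{-s}$. In this case $\eta=y$ and $\frac12L^{C_3/s}\le M\le N$.

Let $u$ be a unit eigenvector of $K_N(k+ze)$ whose eigenvalue satisfies $|E-\lambda(k)|\le y^{4/3}$. We show that $u$ is concentrated in $Q_M$. Apply Lemma \ref{schur} with
\[
S=\{\alpha\in Q_N;\ |p_\alpha(k+ze)-E|\le\Lambda\}.
\]
Taking real parts and using Lemma \ref{cluster}, we see that the clusters have diameter at most $D$. For a cluster $\fc$, put $w=1_{\fc}u$ and $u_{\fc}=Rw$. Since $F1_Su=0$, \eqref{block} gives
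\begin{equation}\label{quasi}
\|(K_N(k+ze)-E)u_{\fc}\|=\|Fw\|\le\varepsilon:=Ce^{-\sigma L/2}.
\end{equation}

We claim that $\|w\|<\varepsilon^{1/2}$ if $\fc$ does not meet $Q_{M/2}$. Suppose not. We have
\[
\Im\langle(K_N(k+ze)-E)u_{\fc},u_{\fc}\rangle=2y\langle(P+x)u_{\fc},u_{\fc}\rangle-\Im E\,\|u_{\fc}\|^2 ,
\]
so \eqref{quasi} implies
\begin{equation}\label{small}
|\langle Pu_{\fc},u_{\fc}\rangle|\le C\big(y^{1/3}+\varepsilon^{1/2}/y\big)\|w\|^2\le C\delta^{1/3}\|w\|^2 .
\end{equation}

\emph{Case 1: $P$ has a constant sign on $\fc$.} Since $\|G_OV_{OS}\|_\sigma\le C/\Lambda$ and $|P_\alpha-P_\beta|\le|\alpha-\beta|$,
\[
|\langle Pu_{\fc},u_{\fc}\rangle|\ge\sum_{\alpha\in\fc}\big(|P_\alpha|-C\Lambda^{-2}(1+|P_\alpha|)\big)|w_\alpha|^2\ge\kappa\|w\|^2 .
\]
This contradicts \eqref{small}.

\emph{Case 2: $P$ changes sign on $\fc$.} Then $\fc$ contains neighbours $\alpha=(\nu,m)$ and $(\nu',m')$ at which the signs differ. Let $j\in\Gamma^*$ be primitive and parallel to $m'-m$. We have $|m\cdot e|\le2L$ and $|m\cdot j|\le\Lambda^2$. All momenta in $\fc$ have length between $\sqrt M/2$ and $2\sqrt N$. For $d\le2$ this contradicts \eqref{cramer}.

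So $d=3$. Let $X$ be the patch defined by $\alpha$ and $j$. Let $\beta\in\fc$ have momentum $m_\beta$, and let $\beta'\in Q_N$ be a neighbour of $\beta$ with momentum $m_\beta+j'$, where $j'\notin\R j$. As $|m_\beta\cdot e|$ and $|m_\beta\cdot j|$ are at most $L^C$, \eqref{cramer} gives $|m_\beta\cdot j'|\ge L^{-C}\sqrt M$. Therefore
\[
|p_{\beta'}(k+ze)-E|\ge M^{1/3}>\Lambda .
\]
In particular $\fc\subset X$, and this lower bound holds at every neighbour of $\fc$ in $Q_N\setminus X$. At those sites $(p-E)u_{\fc}=-Vu_{\fc}$. The part of $u_{\fc}$ at distance greater than $L$ from $\fc$ has norm at most $\varepsilon\|w\|$. Thus $\tilde u=1_Xu_{\fc}$ satisfies
\[
\|u_{\fc}-\tilde u\|\le CM^{-1/3}\|w\|,\qquad
|\langle Pu_{\fc},u_{\fc}\rangle-\langle P\tilde u,\tilde u\rangle|\le L^CM^{-2/3}\|w\|^2 .
\]
On $X$ we have $|P|\le L^C$. By \eqref{pencil}, \eqref{quasi} and $y\le M^{-s}$,
\[
\|(K_X(k)-\Re E)\tilde u\|\le L^CM^{-1/3}\|\tilde u\| .
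\]
As $C_3$ is large, Lemma \ref{patch} gives $|\langle Pu_{\fc},u_{\fc}\rangle|\ge\frac12L^{-C_2}\|w\|^2$. This again contradicts \eqref{small}, and the claim is proved.

The clusters meeting $Q_{M/2}$ lie in $Q_{3M/4}$. Since $u=R1_Su$, the part of $u$ outside $Q_M$ has norm at most $N^C\varepsilon^{1/2}+Ce^{-\sigma M/4}\le\eta^3$. Hence $\|(K_M(k+ze)-E)1_{Q_M}u\|\le C\eta^3$, and \eqref{ann} forces $|E-\lambda(k)|<\eta^{3/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}(ii)}
We use a quantitative form of the Lusin-Privalov argument (see \cite{Ko}). Fix a line $\{k_0+xe\}$ and put $\ell=\{x\in\R;\ k_0+xe\in\cA_e\}$. For $x\in\ell$ and $z\in x+\cT$, let $\cE(z)$ be the mean of the $r$ eigenvalues of $K_N(k_0+ze)$ given by Proposition \ref{cont} at $k=k_0+xe$.

If $x,x'\in\ell$ both serve for $z$, then $|x-x'|\le4\eta(z)$. By \eqref{holder} they select the same eigenvalues. Thus $\cE$ is well defined, and it is holomorphic by the Riesz formula. The discs of radius $\eta(z)/10$ and Cauchy's estimate give
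\[
|\cE'(z)|\le1\quad\text{if }|\Re z-x|\le\Im z\le\delta/2\text{ for some }x\in\ell .
\]
Writing $h=h(N)$, Lemma \ref{flat} and first order perturbation theory give
\[
|\cE(x)-\lambda(k_0+xe)|\le e^{-h},\qquad|\cE'(x)|\le e^{-h},\qquad x\in\ell .
\]

Let $\omega$ be the Poisson integral of $1_{\R\setminus\ell}$ in the upper half-plane. Put $g=\omega+\Im z/\delta$ and $\Omega=\{g<1/2\}$. The interval with centre $\Re z$ and radius $\Im z$ has harmonic measure $1/2$ at $z$. It therefore meets $\ell$ when $z\in\Omega$. Consequently $\Omega$ is bounded, its real boundary points lie in $\ell$, and $|\cE'|\le1$ on it. The maximum principle yields
\begin{equation}\label{two}
\log|\cE'|\le-h(1-2g)\quad\text{in }\Omega .
\end{equation}

Call the point $k_0+xe\in\cA_e$ \emph{good for $e$} if $\omega\le1/8$ on the triangle $\{|\Re z-x|\le\Im z\le\delta/8\}$. On this triangle, \eqref{two} gives $|\cE'|\le e^{-h/2}$. If $k$ and $k'$ are good for $e$, lie on the same line and satisfy $|k-k'|\le\delta/4$, their triangles intersect. Integrating $\cE'$, we find
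\begin{equation}\label{const}
|\lambda(k)-\lambda(k')|\le e^{-h/3}.
\end{equation}

Most points of $\cA$ are good. Indeed, choose $\chi\in C_c(\R^d)$ close to $1_{\cA}$ in $L^1$. As $\delta\to0$, the Poisson integrals of $\chi$ along lines approach the values of $\chi$ at the vertices, uniformly on the triangles and in $e$. The contribution of $1_{\cA_e}-\chi$ is controlled by the weak type $(1,1)$ inequality for the nontangential maximal function on each line. So the points of $\cA$ which are not good have measure at most $C\|1_{\cA}-\chi\|_{L^1}+o(1)$. Let $\cA^N$ be the set of points of $\cA\cap\cB^N$ which are good for all the directions $e_1,\dots,e_d$ of Lemma \ref{dir}. Since $\chi$ is arbitrary, $|\cA\setminus\cA^N|\to0$.

By the continuity of translations in $L^1$ and Fubini's theorem, for large $N$ there is $k\in\cA^N$ with the following property. For at least half of the $(t_1,\dots,t_d)\in[0,\delta/4]^d$, all the points $k+t_1e_1+\dots+t_ie_i$, $1\le i\le d$, lie in $\cA^N$. Since $|\det(e_1,\dots,e_d)|\ge cH^{-d}$, the endpoints $k'$ fill a set of measure at least $c(\delta/H)^d$. By \eqref{const} and Lemma \ref{flat}, each of them satisfies
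\[
\dist\big(\lambda(k),\spec K_N(k')\big)\le e^{-h/4}.
\]
Proposition \ref{log}, applied with $E=\lambda(k)$, now gives
\[
c(\delta/H)^d\,h(N)\le N\exp\big(-(\log N)^{1/100}\big).
\]
The left side is a constant times $N$ divided by a fixed power of $\log N$. This contradiction shows that $\cK$, and hence $\cM$, has purely absolutely continuous spectrum. \qed

\end{document}
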